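\documentclass[12pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\step}[1]{\par\smallskip\textbf{#1}}

\begin{document}

\title{Equivariant bi-Lipschitz stability and orbifold finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a non-collapsing sequence of compact Alexandrov spaces with a common lower curvature bound converge equivariantly, each space carrying an arbitrary closed group of isometries. Then the actions are eventually conjugate to restrictions of the limit action, by homeomorphisms which are uniformly bi-Lipschitz. No equicontinuity is assumed, the orbit spaces may collapse, and the constant does not depend on the groups.

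It follows that Riemannian orbifolds of a given dimension, with sectional curvature and volume bounded below and diameter bounded above, fall into finitely many classes under uniformly bi-Lipschitz orbifold homeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

A non-collapsing limit of compact Alexandrov spaces with a common lower curvature bound is homeomorphic to the spaces which approach it. This is Perelman's Stability Theorem \cite{per,kap}. Perelman also announced that the homeomorphisms can be made bi-Lipschitz, and a proof with uniform constants has recently been given by Lebedeva \cite{leb}.

The corresponding question for symmetries is posed in Fukaya's equivariant Gromov--Hausdorff topology \cite{fuk,fy}. Harvey \cite{har} proved that when a single compact Lie group acts equicontinuously on the sequence, the spaces are eventually equivariantly homeomorphic to the limit. Alattar \cite{ala} allowed the groups to vary, provided that they have the dimension of the limit group. In both theorems the groups are eventually isomorphic to the limit group, the orbit spaces do not collapse, and no Lipschitz bound is obtained. Cyclic groups of rotations converging to a circle are already excluded.

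For arbitrary closed groups, Harvey showed that they eventually embed in the limit group \cite{harconv}. The main theorem of this paper realizes that embedding by a uniformly bi-Lipschitz conjugacy.

\begin{thma}
Let $X_i$ be compact Alexandrov spaces of dimension $n$ and curvature at least $\kappa$, and let $G_i$ be any closed group of isometries of $X_i$. Suppose that $(X_i,G_i)$ converges in the equivariant Gromov--Hausdorff topology to $(X,G)$, where $X$ is compact and of dimension $n$.

Then for large $i$ there are injective Lie group homomorphisms $\phi_i\colon G_i\to G$ and $L$--bi-Lipschitz homeomorphisms $h_i\colon X_i\to X$, witnessing the convergence, such that
\[ h_i\circ g=\phi_i(g)\circ h_i\qquad\text{for all }g\in G_i. \]
The constant $L$ depends only on $n$, $\kappa$ and a lower bound for the volumes of unit balls in $X$.
\end{thma}

In particular $X_i/G_i$ is $L$--bi-Lipschitz to $X/\phi_i(G_i)$, however collapsed these spaces are. The cyclic groups above show that $\phi_i$ need not be onto. One cannot ask for $L\to1$, as is seen by rounding the corners of a square \cite{leb}. Harvey's theorem also allows the induced homeomorphisms of the orbit spaces to be prescribed. No such statement is made here, since those homeomorphisms need not be Lipschitz.

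Theorem A is deduced from a statement about two spaces, in which neither the spaces nor the group need be compact.

\begin{thmb}
For all $n$, $l$ and $v>0$ there are $\delta_*,C,L>0$ with the following property. Let a group $G$ act isometrically on complete $n$--dimensional Alexandrov spaces $X$ and $Y$ of curvature at least $-1$, in which all unit balls have volume at least $v$. Let $\psi\colon X\to Y$ be a $\delta$--approximation, $0<\delta\le\delta_*$, with $d(\psi(gx),g\psi(x))\le\delta$ for all $g$ and $x$. Then there is a $G$--equivariant $L$--bi-Lipschitz homeomorphism $h\colon X\to Y$ within $C\delta$ of $\psi$.

Furthermore, if $E^j_X\subset X$ and $E^j_Y\subset Y$, $1\le j\le l$, are invariant extremal subsets, and $\psi(E^j_X)$ is within Hausdorff distance $\delta$ of $E^j_Y$, then $h$ can be chosen with $h(E^j_X)=E^j_Y$.
\end{thmb}

For trivial $G$ and $l=0$ this is contained in Lebedeva's work. Her theorem is not used in the proof.

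Stability theorems lead to finiteness theorems, in the tradition of Cheeger \cite{che} and Grove, Petersen and Wu \cite{gpw}. A single round sphere carries infinitely many inequivalent actions, so for actions finiteness must be understood up to passing to subgroups.

\begin{corc}
Consider the compact $n$--dimensional Alexandrov spaces with curvature at least $\kappa$, diameter at most $D$ and volume at least $v>0$. There are a number $L$ and finitely many such spaces $X_1,\dots,X_N$ so that every such $X$ admits an $L$--bi-Lipschitz homeomorphism to some $X_j$ which conjugates $\Isom(X)$ into $\Isom(X_j)$.
\end{corc}

For Riemannian orbifolds, finiteness up to orbifold homeomorphism was shown by Proctor for isolated singularities \cite{pro} and by Harvey in general \cite{har}. It can now be given a metric form.

\begin{thmd}
For all $n,\kappa,D$ and $v>0$ there is an $L$ such that the compact connected Riemannian $n$--orbifolds with sectional curvature at least $\kappa$, diameter at most $D$ and volume at least $v$ fall into finitely many classes, any two members of a class being related by an orbifold homeomorphism which is $L$--bi-Lipschitz, as are its local lifts.
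\end{thmd}

The proofs of Perelman and Lebedeva glue local homeomorphisms by means of deformation theorems, which do not come with estimates uniform in a group action. No deformation theorem is used here. The homeomorphism is extended from the more regular part of the space to the more singular part. Near a singular stratum it is first made to commute with an equivariant projection to a smooth manifold, and is then extended by coning in the fibres. The induction is carried out for extremal subsets as well as for whole spaces. Since the graph of a concave function is extremal in the region beneath it, the induction hypothesis then takes the place of Perelman's fibration theorem.

Several ingredients are adapted from earlier work. The energy of Section \ref{ss:energy} is a variant of Lebedeva's, and the weighted Alexander trick and the colouring in Lemma \ref{l:patch} also follow \cite{leb}. Filling a hole by repeating one annulus goes back to the uniqueness of open cone neighbourhoods \cite{kwun}, and is used in \cite{leb} too. An induction on density, combined with coning, appears in the work of Ge, Qian and Tuschmann \cite{gqt}. The stopping function in Proposition \ref{p:cone} is modelled on the neck regions of Jiang and Naber \cite{jn}.

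\section{Preliminaries}

\subsection{Gromov--Hausdorff topologies}

A \emph{$\delta$--approximation} is a map which changes distances by at most $\delta$ and has $\delta$--dense image. Equivariant convergence $(X_i,G_i)\to(X,G)$ of compact spaces is witnessed by $o(1)$--approximations $\psi_i\colon X_i\to X$ and maps $\phi_i\colon G_i\to G$ with $o(1)$--dense image, such that $\psi_i\circ g$ is uniformly $o(1)$--close to $\phi_i(g)\circ\psi_i$. If the spaces converge, a subsequence converges equivariantly \cite[Proposition 3.6]{fy}.

\begin{theorem}[{\cite[Theorem 3.1]{harconv}}]\label{t:hom}
If $G_i$ and $G$ are compact Lie groups, then for large $i$ the maps $\phi_i$ may be taken to be Lie group homomorphisms.
\end{theorem}

Most of the paper concerns sequences, whose index is suppressed. Limits are taken along a non-principal ultrafilter, and statements are asserted for almost all indices. A quantity is \emph{fixed} if it does not depend on the index. The symbols $O(\cdot)$, $o(\cdot)$ and $\ll$ refer to the index. The \emph{limit at $(x,s)$} is the pointed limit of $(s^{-1}X,x)$, and the limit there of a function $f$ is that of $(f-f(x))/s$.

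Two principles are used constantly. First, what holds for every fixed $R$ also holds when $R\to\infty$ slowly enough. Second, an estimate or construction which is available along every sequence of points is available at all points with uniform bounds, since the worst point may be chosen for each index.

A \emph{marking} of a metric space is a list of closed sets $E=E^0,E^1,\dots,E^l$ with $E^j\subset E$. Some may be empty. Isometries, actions and limits are understood to respect markings. A \emph{pointed $\epsilon$--approximation at scale $\rho$} is a map which, after division of all distances by $\rho$, is an $\epsilon$--approximation on the balls of radius $1/\epsilon$ about the base points, and matches the base points and the functions $\min(1,d_{E^j})$ to within $\epsilon$.

Approximations cannot in general be chosen equivariant, so invariant relations are more convenient.

\begin{definition}
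A relation $\sim$ between marked spaces $X$ and $Y$ has \emph{error at most $\epsilon$ on radius $R$} at $x\in E_X$ if $x$ is related to some $y\in E_Y$, and for every such $y$ the following hold. Every point of $B(x,R)$ or $B(y,R)$ is related to some point, and to some point of $E^j$ if it lies in $E^j$. Moreover $|d(x_1,x_2)-d(y_1,y_2)|\le\epsilon$ whenever $x_1\sim y_1$ and $x_2\sim y_2$ are pairs which each have an entry in one of these balls.
\end{definition}

Write $\lip_xh=\limsup_{y\to x}d(hx,hy)/d(x,y)$, and $\lip h$ for its supremum over $x$. An \emph{$L$--embedding} is a homeomorphism $h$ onto its image with $\lip h\le L$ and $\lip h^{-1}\le L$. It is always required to be equivariant, and to satisfy $h(x)\in E^j$ if and only if $x\in E^j$. Such a map changes lengths of curves by a factor of at most $L$. A sequence of $L$--embeddings is \emph{controlled} if $L=O(1)$.

\subsection{Basics of Alexandrov geometry}

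Alexandrov spaces are complete, connected and finite-dimensional. The splitting theorem, volume comparison and the continuity of volume are used freely; see \cite{bgp}. Isometry groups of Alexandrov spaces are Lie groups \cite{fyiso}.

The following facts are in \cite{pp} and \cite[\S\S1, 2, 4]{pet}. As in \cite{pet}, concavity on a space with boundary is required also on its double. The gradient of a semiconcave function $f$ satisfies $df\le\langle\nabla f,\cdot\rangle$, and there is a \emph{supporting vector} $s$ with $df\le-\langle s,\cdot\rangle$. The time $t$ gradient flow of a $\lambda$--concave function is $e^{\lambda t}$--Lipschitz. A closed set $E$ is \emph{extremal} if it is preserved by all gradient flows. Equivalently, for $q\notin E$, every local minimum point of $d_q|_E$ is a critical point of $d_q$. The whole space and the empty set are extremal. Extremality is preserved by limits, by products with Riemannian manifolds, and by quotients by compact groups. Each $E$ has a tangent cone $T_pE\subset T_pX$.

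It follows that extremal subsets of a nonnegatively curved product $\R^k\times F$ are products, and those of a cone are subcones. One further consequence will be needed:
\begin{equation}\label{e:descend}
\parbox{0.8\textwidth}{if $f$ is semiconcave, $x\in E$ and $\nabla_xf\ne0$, then some curve in $E$ leaves $x$ with a velocity $w$ for which $df(w)<0$.}
\end{equation}
Indeed, choose $y$ joined to $x$ by a unique geodesic, with direction $\zeta$, such that $df(\zeta)>0$. Then $w=\nabla_xd_y$ satisfies $\langle w,s\rangle\ge-\langle\zeta,s\rangle\ge df(\zeta)>0$.

A \emph{marked Alexandrov space} is one marked by extremal sets. A ball $B(x,R)$ in a marked metric space is a \emph{$\delta$--ball} if it is isometric, preserving the centre, to a ball in a marked Alexandrov space of curvature at least $-\delta R^{-2}$. Dimensions are always bounded along a sequence. A closed ball of radius $R$ is \emph{$(k,\delta)$--strained} if it contains points $a_{\pm1},\dots,a_{\pm k}$ with
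\[ d(a_j,a_{-j})\ge(2-\delta)R,\qquad d(a_j,a_{j'})\ge(\sqrt2-\delta)R\quad(j'\ne\pm j). \]

\begin{lemma}\label{l:action}
Let a compact Lie group $K$, with a bi-invariant Riemannian metric, act continuously and isometrically on an Alexandrov space $F$. Then $C(y)=\sup_{g\neq1}d(y,gy)/d(1,g)$ is bounded on bounded sets.
\end{lemma}

\begin{proof}
It is enough to consider the identity component. Subdividing one-parameter subgroups shows that the supremum is an upper limit as $g\to1$. If $C(y)>0$, realize it by $g_j\to1$ such that the directions from $y$ to $g_jy$ converge to some $w$. By the first variation formula,
\[ \frac{d_z(g_jy)-d_z(y)}{d(y,g_jy)}\longrightarrow D(z)=-\cos\angle(\Uparrow_y^z,w). \]
By volume comparison, for $y$ in a given ball the points $z$ of that ball with $|D(z)|\le c$ have volume at most a constant times $c$. So $\int\varphi D\ne0$ for some compactly supported continuous $\varphi$. After convolution on $K$, the map $g\mapsto\varphi\circ g$ may be assumed Lipschitz into $L^1$. Then $\int\varphi(z)d_z(gy)\,dz$ is Lipschitz in $g$, and so $C(y)<\infty$.

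Hence $C\le C_0$ on some bounded set of positive volume. For $y$ in a given ball this set contains a point $z$ with $|D(z)|\ge c$, where $c>0$ is independent of $y$. As $|d_z(gy)-d_z(y)|\le d(z,g^{-1}z)$, it follows that $C(y)\le C_0/c$.
\end{proof}

\subsection{Flat functions}

A function $f$ is \emph{$\delta$--flat at $(x,s)$} if some $\delta$--ball $B(x,R)$ with $R\ge s/\delta$ contains points $a,b$ such that $d(a,b)\ge(2-\delta)R$ and $f-d_a$ is $\delta$--Lipschitz on $B(x,2s)$. A sequence $f$ is \emph{flat at $(x,s)$} if it is $o(1)$--flat at $(x,Cs)$ for every fixed $C$. It is then flat at $(x',s')$ whenever $s'$ and $d(x,x')$ are $O(s)$.

\begin{lemma}\label{l:flat}
Let $B(x,R)$ be an $o(1)$--ball, $R\gg s$. The limits of flat functions at $(x,s)$ are exactly the unit linear functions of the Euclidean factor of the limit space. If a linear combination of flat functions with bounded coefficients has limit zero, then it is $o(1)$--Lipschitz on $B(x,Cs)$ for each fixed $C$.
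\end{lemma}

\begin{proof}
Triangles in a space of directions have perimeter at most $2\pi$, so
\begin{equation}\label{e:opposite}
\tilde\angle ayb=\pi-o(1)\quad\Longrightarrow\quad\lip_y(d_a+d_b)=o(1).
\end{equation}
For $a,b$ as in the definition, the geodesics from $x$ converge to a line. By comparison and \eqref{e:opposite}, $d_a$ converges to its Busemann function. Conversely, remote points of a line can be lifted.

Now let $d(x,y)=O(s)$. For each unit vector $u$ of the Euclidean factor let $q_u$ converge to the translate of $\lim y$ by $u$. If $f$ is flat with limit $\langle u,\cdot\rangle$, then $\lip_y(f+d_{q_u})=o(1)$ by \eqref{e:opposite}. The directions from $y$ to the $q_u$ converge to unit vectors $\zeta_u$ in the limit of the cones $T_yX$, with $\angle(\zeta_u,\zeta_{u'})\ge\angle(u,u')$. Thus $\zeta_{-u}=-\zeta_u$, all these inequalities are equalities, and $u\mapsto\zeta_u$ is linear with values in the Euclidean factor. By the first variation formula, the combination has $\lip_y=o(1)$.
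\end{proof}

In particular, if $k$ flat functions converge to orthonormal coordinates, they do so at all smaller scales. Below, $\dim$ denotes Hausdorff dimension.

\begin{lemma}\label{l:dim}
Let $\delta$ be small, depending on the dimension of the space. If $x\in E$, $B(x,R)$ is a $\delta$--ball and $\bar B(x,R/2)$ is $(k,\delta)$--strained, then $\dim(E\cap B(x,R))\ge k$. Consequently an integer upper bound on $\dim E$ passes to limits.
\end{lemma}

\begin{proof}
Take a sequence with $\delta=o(1)$, a scale $s\ll R$, and the strainer map $f$ to $\R^k$. For $|t-f(x)|\le s/10$ let $y$ minimize $|f(y)-t|+d(x,y)/2$ on $E\cap\bar B(x,s)$. Suppose that $\rho=|f(y)-t|>0$. In the limit at $(y,\rho)$ the map $f$ is a projection and $E$ is a product. So some $y'\in E$ has $d(y,y')=\rho+o(\rho)$ and $|f(y')-t|=o(\rho)$, contradicting minimality. Thus $f(E)$ contains a ball.

The points of an Alexandrov space which are not centres of arbitrarily small $(k,\delta)$--strained balls form a set of dimension at most $k-1$ \cite[\S10]{bgp}. Since strained balls lift, the last claim follows.
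\end{proof}

\subsection{A monotone energy}\label{ss:energy}

Fix $n$, $k$ and $l$. Let $B$ be a closed unit ball in a marked space, and put $\mu_j=\min(1,d_{E^j})$. Each $q$--tuple in $B$ gives a vector in $[-1,2]^{N_q}$, listing its mutual distances and its values of the $\mu_j$. Let $D_q(B)$ be the set of points of this cube which are dominated, coordinate by coordinate, by such a vector. Let $\st(B)$ be the least $\delta\ge0$ for which $B$ is $(k+1,\delta)$--strained. For $\tau>0$ put
\[ \En_*(B)=\sum_{q\ge1}2^{-q}3^{-N_q}|D_q(B)|,\qquad \En_\tau(B)=\En_*(B)+\bigl(3-3\st(B)/\tau\bigr)_+. \]
These are continuous under convergence of marked Alexandrov spaces, and $0\le\En_*\le1$. If $\En_\tau\ge2$, then $\st\le2\tau/3$. If the space splits off $\R^{k+1}$, then $\En_\tau\ge3$. Write $\En_\tau(c,\rho)$ for the value on $\bar B(c,\rho)$ rescaled to unit size.

\begin{lemma}[cf.\ {\cite[Lemma 4]{leb}}]\label{l:rigid}
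Let $\zeta\colon B'\to B$ be a $1$--Lipschitz surjection, not increasing any $\mu_j$, between unit balls in nonnegatively curved marked Alexandrov spaces of dimension at most $n$. Then $\En_*(B')\ge\En_*(B)$ and $\st(B')\le\st(B)$. For each $\epsilon>0$ there is $\xi>0$ such that if $\En_*(B')\le\En_*(B)+\xi$, then $\zeta$ changes distances and the $\mu_j$ by at most $\epsilon$.
\end{lemma}

\begin{proof}
Any section $\sigma$ of $\zeta$ decreases neither distances nor the $\mu_j$, which gives the inequalities. For the last claim it suffices, by compactness, to treat equality. Each $D_q$ is the closure of its interior, so then $D_q(B')=D_q(B)$ for all $q$. By compactness there is a map $\sigma'\colon B'\to B$ decreasing neither distances nor the $\mu_j$. A non-contracting self-map of a compact metric space is a surjective isometry, under which every point is recurrent. Applying this to $\sigma\sigma'$ and $\sigma'\sigma$ shows that $\sigma$ is a surjective isometry preserving the $\mu_j$.
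\end{proof}

For $\lambda\ge1$ let $\Ex_c^\lambda$ be the gradient flow of $d_c^2/2$ for time $\log\lambda$. It preserves the marking, and sends the point at fraction $1/\lambda$ along any geodesic from $c$ to the end of that geodesic. It maps $\bar B(c,\rho)$ onto $\bar B(c,\lambda\rho)$. In curvature at least $-\varkappa$ the function $d_c^2/2$ is $(1+\varkappa d_c^2)$--concave, so the Lipschitz constant there is at most $\lambda\exp(2\varkappa\lambda^2\rho^2)$. Hence, if $B(c,R)$ is an $o(1)$--ball,
\begin{equation}\label{e:monotone}
\En_\tau(c,\rho')\ge\En_\tau(c,\rho)-o(1)\qquad\text{for }\rho'\le\rho\ll R,
\end{equation}
and similarly for $\En_*$ and $-\st$.

Where the energy is nearly constant, the space looks like the same cone at all scales. The next lemma shows that the identification with that cone is canonical.

\begin{lemma}\label{l:neck}
Given $\tau,\epsilon>0$, the following holds for all small $\xi>0$. Let $X$ be a marked $n$--dimensional Alexandrov space of curvature at least $-\xi$. Let $\psi$ be a pointed $\xi$--approximation at scale $1$ from $(X,p)$ to a nonnegatively curved marked $n$--dimensional cone $Z=\R^k\times C$, whose energy $\En_\tau(Z)$ at the vertex is at most $5/2$. Let $f=-(d_{a_1},\dots,d_{a_k})$, where the $\psi(a_j)$ are within $\xi$ of the standard basis of $\R^k$.

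Call $(c,\rho)$ a \emph{centre} if $c\in E\cap B(p,\xi)$, $0<\rho\le\xi$ and $\En_\tau(c,\rho)\le\En_\tau(Z)+\xi$. Let $w_{c,\rho}\colon B(c,\rho/\epsilon)\to C$ be the second component of $\rho\cdot\psi\circ\Ex_c^{1/\rho}$. Then:
\begin{enumerate}
\item $(f-f(c),w_{c,\rho})$ is a pointed $\epsilon$--approximation at scale $\rho$ from $(X,c)$ to $Z$;
\item if $(c',\rho')$ is another centre and $\rho'\le\rho$, then $d(c,c')\le2|f(c)-f(c')|+\epsilon\rho$, and $d(w_{c,\rho},w_{c',\rho'})\le\epsilon\rho$ wherever both are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence with $\xi=o(1)$, and write $Z=\R^k\times C$ also for the limit cone. Since $\En_\tau(Z)<3$, the cone $C$ has no line. The maps $\Ex_c^{1/\rho}$ converge to a $1$--Lipschitz map $\zeta$ from the limit at $(c,\rho)$ to $Z$, taking balls about $c$ onto balls of the same radius. By \eqref{e:monotone} and Lemma \ref{l:rigid}, applied at every fixed radius at least one, $\zeta$ is an isometry of marked spaces.

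Let $a$ converge at scale one to a unit vector $u\in Z$, and let $x$ converge at scale $\rho$ to $\zeta^{-1}(z)$. Then
\begin{equation}\label{e:busemann}
d(a,c)-d(a,x)=\rho\langle u,z\rangle+o(\rho).
\end{equation}
To see this, let $a'$ converge to $z$ at scale one. Since $\zeta$ is injective, $x$ may be taken to lie at fraction $\rho$ along $[ca']$. Let $y$ lie at fraction $\rho$ along $[ca]$. Then $\tilde\angle aca'\le\tilde\angle acx\le\tilde\angle ycx$, and both outer terms tend to $\angle(u,z)$. This proves \eqref{e:busemann}, and taking $a=a_j$ proves (1).

The same argument applies to both $c$ and $c'$ at the scale $\bar\rho=\max(\rho,d(c,c'))$, by \eqref{e:monotone}. The limit there is a cone with vertex $c$ and also with vertex $c'$. As $C$ has no line, $\zeta(c')$ lies in $\R^k\times\{0\}$. So $d(c,c')=|f(c)-f(c')|+o(\bar\rho)$, giving the first half of (2). If $x$ lies in both domains, then $\bar\rho=O(\rho)$, and \eqref{e:busemann} gives $d(a,c)-d(a,c')=o(\rho)$ for $u\in C$. By \eqref{e:busemann} again, the limits of $w_{c,\rho}(x)/\rho$ and $w_{c',\rho'}(x)/\rho$ have the same scalar product with every $u\in C$. They are therefore equal.
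\end{proof}

\section{Cone bundles}

Fix $n,k,l,m$ and $v>0$. A ball $B(x,R)$ with $x\in E$ is \emph{$\delta$--admissible} if it is an $n$--dimensional $\delta$--ball of volume at least $(v-\delta)R^n$, $\dim(E\cap B(x,R))\le k+m$, and $\bar B(x,R/2)$ is $(k,\delta)$--strained. A sequence $(x,s)$ is \emph{admissible} if $B(x,R)$ is $o(1)$--admissible for some $R\gg s$. The limit at $(x,s)$ is then a marked product $\R^k\times F$, with base point $(0,o)$, in which every ball of radius $R$ has volume at least $vR^n$. By Lemma \ref{l:dim}, $\dim E_F\le m$.

From now on $G$ is a second countable locally compact group acting properly by isometries. It may vary along the sequence.

\begin{definition}
An admissible sequence $(p,r)$ is \emph{axial} if $F$ contains no line and the group $K$ of marked isometries of $F$ fixes $o$. Its \emph{axis} is $\R^k\times\{o\}$.

An \emph{axis projection} at $(p,r)$ is an equivariant map $\pi$ from $G\cdot B(p,Rr)$, for some $R\to\infty$, to a Riemannian $k$--manifold $N$ with an isometric $G$--action, satisfying the following. There is a chart about $\pi(p)$ in which $N$, at scale $r$, converges smoothly to $\R^k$. In it the coordinates of $\pi$ are flat and converge to the projection $\R^k\times F\to\R^k$. Finally, $d(\pi p,g\pi p)=O(r)$ only if $d(p,gp)=O(r)$.
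\end{definition}

Call $g$ \emph{bounded} if $d(p,gp)=O(r)$. At an axial point such elements converge to elements of $\Isom(\R^k)\times K$, and $d(\pi p,g\pi p)=d(p,gp)+o(r)$. The invariant function
\[ \rad(x)=\bigl(d(x,Gp)^2-d(\pi x,G\pi p)^2\bigr)_+^{1/2} \]
converges to the distance from the axis. A map is \emph{fibred} if it commutes with the projections to $N$.

\begin{lemma}\label{l:axial}
Let $\xi$ be as in Lemma \ref{l:neck} and $\theta\le5/2$. Suppose that $(p,r)$ is admissible, and that $\theta-\xi\le\En_\tau\le\theta$ at all scales at the base point of the limit. Then $o$ is the only point of $E_F$ at which $\En_\tau\le\theta$ at all scales, and $(p,r)$ is axial.
\end{lemma}

\begin{proof}
Let $o'$ be another such point. Apply Lemma \ref{l:neck}(2) to $\R^k\times F$, viewed at a large scale $\lambda$, and its asymptotic cone, with $c=(0,o)$, $c'=(0,o')$ and the $a_j$ on the axis. Let $\lambda\to\infty$ and $\rho\to0$. Then $f(c)-f(c')\to0$, so $o'=o$. There is no line in $F$ because $\theta<3$.
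\end{proof}

The next result is proved in Section \ref{s:smoothing}.

\begin{proposition}\label{p:smooth}
\textup{(1)} Let $r$ be an invariant $o(1)$--Lipschitz function on $X$. Let $p_\alpha$ be points whose orbits are $r/2$--separated, such that every $(p_\alpha,r)$ is axial and every point of $\bigcup Gp_\beta$ within $O(r)$ of $p_\alpha$ converges to the axis. Then one map $\pi$ is an axis projection at all the $p_\alpha$.

Suppose also that an invariant relation with $Y$ has error $o(r)$ on a radius $\gg r$ at each $p_\alpha$, and that $p_\alpha\sim p'_\alpha$ with $(p'_\alpha,r)$ admissible. Then there is an axis projection $\pi'$ at all the $p'_\alpha$, with the same target and the same limits as $\pi$.

\textup{(2)} Let $\pi$ be an axis projection at $(p,r)$. Over $G\cdot B(\pi p,Rr)$, for some $R\to\infty$, there is a $G$--equivariant principal $K$--bundle $P$ with an invariant connection. In a trivialization over the chart, the connection converges smoothly to the trivial one, and each bounded $g$ converges smoothly to its limit in $\Isom(\R^k)\times K$.
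\end{proposition}

Rescale so that $r=1$, and let $K$ act continuously and isometrically on a fixed nonnegatively curved marked Alexandrov space $F'$. Give $P$ the connection metric, with fibres carrying a bi-invariant metric scaled by a factor which tends slowly to infinity. Then $P$ has curvature at least $-o(1)$. The \emph{model} with fibre $F'$ is the metric quotient
\[ M(F')=P\times_KF', \]
marked by the sets $P\times_KE^j_{F'}$. Its projection to $N$ is also written $\pi$.

Extending the metric of $P$ from the chart to $\R^k\times K$ by a cutoff shows that balls of slowly growing radius in $M(F')$ are $o(1)$--balls. By Lemma \ref{l:action}, in the trivialization the metric is $(1+o(1))$--bi-Lipschitz to the product metric on bounded sets. Up to an $o(1)$--Lipschitz error each coordinate of $\pi$ is the distance to a remote fibre, so it is flat by \eqref{e:opposite}.

When $F'=F$, the model and $X$ have the same limit, on which bounded elements of $G$ act in the same way. Relate points whose positions in this limit differ by a slowly decreasing $o(1)$, and saturate under $G$. This gives an invariant relation between $M(F)$ and $X$ with error $o(1)$ on a radius tending to infinity.

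If $F'$ is a cone whose vertex is fixed, then $M=M(F')$ is a \emph{cone bundle}. It has an invariant radial function $|z|$ and equivariant dilations $D_\lambda$ of the fibres. Write $M[a,b]=\{z\in E_M:a\le|z|\le b\}$, and similarly for other intervals.

For a map $\sigma$ to $N$ near $\pi$, the difference $\sigma-\pi$ is taken in the chart. The expression $\pi+\chi(\sigma-\pi)$ denotes interpolation along geodesics of $N$, so that it is equivariant when $\sigma$ is equivariant and $\chi$ is invariant. If $\lip\sigma$ and $d(\sigma x,\pi x)\lip_x\chi$ are bounded, it differs from the Euclidean interpolation by a map with $\lip=o(1)$.

\begin{lemma}\label{l:transport}
Let $M$ be a model and $\sigma\colon E_M\to N$ an equivariant map, equal to $\pi$ outside the $G$--translates of a bounded set, with $d(\sigma,\pi)\le1$ and $\lip(\sigma-\pi)\le1/4$. Let $\Psi_\sigma(z)$ be the parallel transport of $z$ along the geodesic from $\pi(z)$ to $\sigma(z)$. Then $\Psi_\sigma$ is a $2$--embedding of $E_M$ onto itself.
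\end{lemma}

\begin{proof}
In the trivialization, transport from $t$ to $t'$ is an element $\gamma(t,t')\in K$ whose derivatives are $o(1)$. The equation $\Psi_\sigma(t,y)=(t',y')$ says that $y=\gamma(t,t')^{-1}y'$ and $t=t'-(\sigma-\pi)(t,y)$. After substitution of $y$, Lemma \ref{l:action} shows that the right side is a contraction in $t$. So $\Psi_\sigma$ is a proper continuous bijection. For nearby $z,z'$ it changes the difference of first coordinates by at most $(1/4+o(1))d(z,z')$, and the distance between second coordinates by $o(1)d(z,z')$.
\end{proof}

Thus an embedding $h$ of part of a model, with $\pi h-\pi$ small in value and in $\lip$, can be \emph{straightened}. Put $\sigma=\pi+\chi(\pi h-\pi)$ for an invariant cutoff $\chi$. Then $h\circ\Psi_\sigma^{-1}$ is fibred on $\Psi_\sigma\{\chi=1\}$.

The next lemma fills a hole. In it, lengths are measured in a unit which is at most a fixed multiple of the scales of the two bundles.

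\begin{lemma}\label{l:fill}
Let $M$ and $M'$ be cone bundles over an invariant open set $U\subset N$, in which the same sets $E^j$ are empty. Let $Y$ be a marked $G$--space over $U$ with a continuous invariant function $\rad\ge0$. Fix $R\ge10$ and $0<\mu<1/2$. Let $h\colon M(1/5,5R)\to Y$ and $e\colon M'[0,2)\to Y$ be controlled fibred open embeddings such that
\begin{enumerate}
\item $|z|/2\le\rad h(z)\le2|z|$, and $\operatorname{im}h\supset\{1/2\le\rad\le2R\}$;
\item $\rad\circ\, e<R/2$ everywhere, $\rad\circ\, e<1/2$ on $M'[0,\mu]$, and $e(M'[0,1/2])\supset\{\rad\le4\}$.
\end{enumerate}
Then there is a controlled fibred homeomorphism $H$ from $M[0,5R)$ onto $\operatorname{im}h\cup\{\rad<1\}$ which equals $h$ on $M[R,5R)$.
\end{lemma}

\begin{proof}
The set $V=\{\rad\le2\}\setminus h(M(1,5R))$ is closed. Put $Y_0=V\cup h(M[1,R])$ and $Y_1=V\cup h(M[1,2])$. Let $\alpha\colon Y_0\to Y_1$ compress $h(M[3/2,R])$ radially onto $h(M[3/2,2])$, and be the identity elsewhere. Let $\beta\colon Y_0\to Y_0$ be radial in the coordinates $e$, equal to $eD_\mu e^{-1}$ on $e(M'[0,1/2])$, and the identity off $e(M'[0,1])$.

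Then $T=\alpha\beta$ is a controlled fibred homeomorphism $Y_0\to Y_1$. By (2) it equals $eD_\mu e^{-1}$ on $Y_1$, so the sets $T^jY_0$ shrink to the image of the zero section. Also $T$ takes $h(z)$ to $h(D_{2/R}z)$ when $|z|=R$. Let $\omega\colon M[\mu R,R]\to M[2,R]$ be radial and affine in the radius, and define
\[ H=T^j\circ h\circ\omega\circ D_\mu^{-j}\quad\text{on }M[\mu^{j+1}R,\mu^jR],\qquad j\ge0. \]
These maps agree on the common boundaries. Setting $H=e$ on the zero section gives a homeomorphism $M[0,R]\to Y_0$.

For $j\ge1$, the $j$th piece of $e^{-1}H$ is the conjugate by $D_\mu^{j-1}$ of the first, which is a controlled fibred embedding into $M'[\mu^2,1/2]$. Conjugating $(t,w)\mapsto(t,g_t(w))$ by $D_\lambda$ leaves the bounds in $w$ unchanged and multiplies the rate of change of $g_t$ in $t$ by $\lambda\le1$. So the pieces are uniformly controlled. Finally $|e^{-1}H(z)|$ is comparable to $|z|$, which gives the bounds on the zero section.
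\end{proof}

Fillings made over different parts of $N$ can be combined.

\begin{lemma}\label{l:patch}
There is a constant $C_k\ge1$ with the following property. Let $X_0$ and $Y_0$ be marked $G$--spaces over $N$, and $\rad$ an invariant function on $X_0$. Let $A\subset N$ be invariant and open, and let $s>0$ be an invariant $\frac12$--Lipschitz function on $A$, at most a fixed multiple of the scale of $N$. Fix $\beta>0$. Suppose that over each $U_t=G\cdot B(t,s(t))$, $t\in A$, there are controlled fibred open embeddings
\begin{enumerate}
\item $H_t$ of $X_0$ into $Y_0$, such that over $U_t\cap U_{t'}$ the maps $H_t$ and $H_{t'}$ have the same image and agree where $\rad\ge\beta s(t)$;
\item $\Phi_t$ of some $M[0,c)$ into $X_0$, with image containing $\{\rad\le C_k\beta s(t)\}$ and $\bigl|\rad\Phi_t(z)-|z|\bigr|\le|z|/10+\beta s(t)$.
\end{enumerate}
Then there is a controlled fibred open embedding $H$ over $A$, with the same image on each fibre as the $H_t$. It agrees with $H_t$ where $\rad\ge C_k\beta s(t)$, and on every fibre on which all the $H_t$ defined there agree.
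\end{lemma}

\begin{proof}
Let $u$ be a controlled fibred homeomorphism of a cone bundle, supported in $M[0,c']$, and let $\lambda$ be an invariant function from the base to $[0,1]$ with $c'\lip\lambda=O(1)$. Put $u^\lambda=D_\lambda uD_\lambda^{-1}$, with $u^\lambda$ the identity where $\lambda=0$. This map is controlled. Indeed, on its support $|w|\le\lambda c'$, so that $\lambda u_t(w/\lambda)$ changes with $\lambda$ at a rate $O(c')$. Its displacement is at most $2\lambda c'$, which deals with the points where $\lambda=0$. Its inverse is $(u^{-1})^\lambda$. Two embeddings $H',H''$ as in (1) are now interpolated by $H'\circ(H'^{-1}H'')^\lambda$, computed in the coordinates $\Phi_t$. The radius outside which all the maps agree grows by at most an absolute factor.

Choose a maximal family of points $t_\alpha\in A$ with the sets $G\cdot B(t_\alpha,s(t_\alpha)/20)$ disjoint. By packing, the $U_{t_\alpha}$ can be given $J=J(k)$ colours so that sets of one colour are disjoint. Let $w_j$ be the sum of the functions $(1-d(\cdot,Gt_\alpha)/s(t_\alpha))_+$ of colour $j$, and put $v_j=\max(w_1,\dots,w_j)$ and $v_0=0$. Given an embedding over $\{v_{j-1}>\frac{j-1}{2J}\}$, obtain one over $\{v_j>\frac{j}{2J}\}$ by interpolating to the $H_{t_\alpha}$ of colour $j$, with
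\[ \lambda=\frac{(w_j-c_j)_+}{(w_j-c_j)_++(v_{j-1}-c_j)_+},\qquad c_j=\frac{2j-1}{4J}. \]
The denominator is at least $1/4J$. Since $v_J>1/2$ on $A$, the lemma follows after $J$ steps.
\end{proof}

\section{Equivariant stability}

The following local statement will be proved by induction on $m$, for all $n$ and $k$ at once. The number $m$ bounds the dimension of $E$ transverse to the $k$ strained directions.

\begin{theorem}\label{t:local}
Let $m\ge-1$. For all $n,k,l$, $v>0$ and $0<\eta\le1$ there are $\delta\in(0,\eta)$ and $L$ with the following property. Let $G$ act on marked metric spaces $X$ and $Y$, and let $\sim$ be an invariant relation between them. Let $W\subset E_X$ be invariant, and let $s$ be an invariant $\delta$--Lipschitz function on $X$, positive on $W$. Suppose that at each $x\in W$ the relation has error at most $\delta s(x)$ on the radius $R=s(x)/\delta$, and that the balls of radius $R$ about $x$ and about the points of $E_Y$ related to $x$ are $\delta$--admissible.

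Then there is an $L$--embedding $h$ from an open neighbourhood of $W$ in $E_X\cap\bigcup_{x\in W}B(x,s(x))$ onto an open subset of $E_Y$, such that:
\begin{enumerate}
\item the image contains every point of $E_Y$ related to a point of $W$;
\item $d(h(x),y)\le\eta s(x)$ whenever $x\sim y$ and $h(x)$ is defined;
\item if $x\in W$, $x\sim y$, and $f,f'$ are $\delta$--flat at $(x,s(x))$ and $(y,s(x))$ and differ by at most $\delta s(x)$ on related pairs starting in $B(x,s(x))$, then $\lip_x(f'\circ h-f)\le\eta$.
\end{enumerate}
\end{theorem}

Call this statement $S(m)$. By Lemma \ref{l:dim}, $S(-1)$ holds with $W$ necessarily empty. Until the proof is complete, assume that $m\ge0$ and that $S(m-1)$ holds.

\subsection{Nonnegatively curved fibres}

\begin{lemma}\label{l:core}
Let $F$ be a nonnegatively curved marked Alexandrov space with Euclidean volume growth, $E\ne\emptyset$ and $\dim E\le m$. Let $K$ be a compact group of isometries of $F$. Then $K$ fixes a point $o$ lying in every nonempty $E^j$, with the following property. For every $R$ there are an $L$ and an open $L$--embedding $e$ of $\{w\in T_oE:|w|<2\}$ onto a bounded subset of $E$, such that $e(0)=o$ and $e\{|w|\le1/2\}\supset E\cap B(o,R)$.
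\end{lemma}

\begin{proof}
Assume that $F$ is not a point.

\step{Find a soul.}
Let $b_j$ be a dense sequence among the concave Busemann functions $\lim(d_{\gamma(t)}-t)$, adjusted by constants to vanish at one point. The function
\[ u=-\sum_j2^{-j}\int_Ke^{-b_j\circ g}\,dg \]
is invariant and concave. Along any ray, some $b_j\circ g$ decreases linearly for an open set of $g$. So the superlevel sets of $u$ contain no rays and are compact.

If $u$ were constant on a geodesic, then every Busemann function would be constant on it. All rays from its midpoint would be perpendicular to it, so their directions would have measure zero, contradicting Euclidean volume growth. Thus $u$ has a unique maximum point $o$. The gradient flow of $u$ converges to $o$, which therefore lies in every nonempty $E^j$.

\step{A neighbourhood of the soul is a cone.}
Relate $w\in T_oF\setminus\{0\}$ to $y\in F$ if some logarithm of $y$ at $o$ lies within $\epsilon|w|$ of $w$. This relation is invariant under the isotropy action. For small $|w|$ its error on the radius $|w|/4$ is at most a constant times $\epsilon|w|$. The radial direction provides one strainer. So $S(m-1)$ applies with $k=1$, $s=\delta|w|/4$ and $\epsilon$ small. The resulting map nearly preserves the distance from the vertex. It extends by $0\mapsto o$ to an open $L$--embedding of a small ball of $T_oE$ into $E$.

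\step{Graphs are extremal.}
Fix $a<u(o)$. For $\lambda>0$ put $u_\lambda=\lambda(u-a)$ and $F_\lambda=\{(x,t):t\le u_\lambda(x)\}$. This is a convex subset of $F\times\R$, and hence an Alexandrov space. The claim is that the graph $\Gamma^j$ of $u_\lambda$ over $E^j$ is extremal in $F_\lambda$.

Let the distance from $q=(y,t_0)\in F_\lambda$ have a local minimum on $\Gamma^j$ at the point over $x$, and put $\mu=u_\lambda(x)-t_0$. Then the differential of $\varphi=d_y^2/2+\mu u_\lambda$ is nonnegative on velocities of curves in $E^j$ leaving $x$. If $\mu<0$, then $u(y)>u(x)$, so $\nabla_xu$ makes an acute angle with a direction to $y$ and $d\varphi(\nabla_xu)<0$. This is impossible, since the gradient curve stays in $E^j$. Thus $\mu\ge0$, the function $\varphi$ is semiconcave, and $d_x\varphi\le0$ by \eqref{e:descend}. On $F_\lambda$ the first-order change of $d_q^2/2$ is that of $d_y^2/2+\mu t$, which is at most that of $\varphi$. So the point is critical, as claimed.

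\step{Trivialize between levels.}
As $\lambda\to\infty$, the sets $F_\lambda$ converge in $F\times\R$ to $\{u\ge a\}\times\R$, without collapse. Put $S^j=E^j\cap\{u=a\}$. The limit of $\Gamma^j$ lies between $S^j\times\{0\}$ and $S^j\times\R$. Being extremal, it is a product, so it equals $S^j\times\R$. The graphs have dimension at most $m$, and by Lemma \ref{l:dim} so does their limit. The coordinate $t$ is flat on both spaces.

Apply $S(m-1)$ with $k=1$ and $\eta=1/100$ to $\{u\ge a\}\times\R$ and $F_\lambda$, relating nearby points of $F\times\R$. Take $W=S^0\times[-4,4]$, a small constant $s$, and $\lambda$ large. The resulting $h$ changes $t$ by a function which is small in value and in $\lip$. Straightening along the lines $\{x\}\times\R$ identifies $S^0\times(-1,1)$ with $\Gamma^0\cap\{|t|<1\}$, preserving $t$.

Thus $u|_E$ has an equivariant bi-Lipschitz trivialization, respecting the marking, near every level below $u(o)$. By compactness, finitely many slides along these trivializations carry any neighbourhood of $o$ in $E$ over any given superlevel set, while fixing $o$. Compose them with the conical neighbourhood and rescale the domain.
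\end{proof}

\subsection{The induction on energy}

Fix $n,k,l,v$. Let $\eta_0>0$ be small, depending only on $n$, and let $\delta_0,L_0$ be given by $S(m-1)$ for $n,k+1,l,v,\eta_0$. Write $\En=\En_{\delta_0}$ and $a_0=10^{-8}/C_k$. Fix $\epsilon$ small compared with $a_0\delta_0^2$. Then fix $\xi_0<1/10$ so small that $\xi=4\xi_0$ is allowed in Lemma \ref{l:neck} for $\delta_0$ and $\epsilon$, and in Lemma \ref{l:rigid} for $\epsilon^2$. An axial sequence is \emph{pinched} if $\En$ varies by at most $\xi_0$ over all scales at the base point of its limit.

Let $\pi$ be an axis projection at $(p,r)$, and write $U(c)=G\cdot B(\pi p,cr)$. A \emph{cone chart} is a controlled fibred open embedding $\Phi\colon M[0,10r)\to E_X$, where $M$ is a cone bundle over $U(10)$. Its image must contain $\{\rad\le8r\}$ over $U(10)$, and it must satisfy
\[ \bigl|\rad\Phi(z)-|z|\bigr|\le|z|/10+a_0r. \]

An \emph{$L$--transport} is a rule $(x,t)\mapsto\Psi(x,t)$ with the following property. Let $\sigma$ be an equivariant map from the part of $E_X$ on which $\pi$ is defined to $N$. Suppose that $\sigma=\pi$ outside the part of $\{\rad\le5r\}$ over $U(9)$, that $d(\sigma,\pi)\le r/L$, and that $\lip(\sigma-\pi)\le1/L$. Then $\Psi_\sigma(x)=\Psi(x,\sigma(x))$ is an $L$--embedding of its domain onto itself, with $\pi\Psi_\sigma=\sigma$ and $d(x,\Psi_\sigma x)\le L\,d(\pi x,\sigma x)$. By Lemma \ref{l:transport}, a cone chart gives an $L$--transport, where $L$ depends only on the constant of the chart.

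Finally, a \emph{limit datum} is a sequence satisfying the hypotheses of Theorem \ref{t:local} with $\delta=o(1)$. A \emph{flat pair} at $x\in W$ consists of functions $f,f'$ which are flat at $(x,s)$ and $(y,s)$, for $y\sim x$, and have the same limit. By Lemma \ref{l:flat}, up to $o(1)$--Lipschitz errors every flat pair has the form $(d_a,d_{a'})$ with $a\sim a'$. So it remains a flat pair at all smaller scales which are much larger than the error of the relation.

For $\theta\le2$, consider two statements.

\begin{itemize}
\item[$C(\theta)$:] There is a fixed $L$ such that every axis projection at a pinched sequence, whose limit has $\En\ge\theta$ at all scales at the base point, has a cone chart and an $L$--transport.
\item[$T(\theta)$:] For every fixed $\eta>0$ and every limit datum with $\En(x,s(x))\ge\theta-o(1)$ on $W$, there is a controlled embedding $h$, with domain and image as in Theorem \ref{t:local}, such that $d(h(x),y)=o(s)$ for $x\sim y$, and $\lip_x(f'h-f)\le\eta+o(1)$ for every flat pair at a point $x\in W$.
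\end{itemize}

\begin{proposition}\label{p:cone}
$C(2)$ holds, and $C(\theta)$ and $T(\theta)$ together imply $C(\theta-\xi_0)$.
\end{proposition}

\begin{proof}
Let $(p,r)$ be pinched, and rescale so that $r=1$. The maps $\Ex_o^\lambda\colon F\to\lambda^{-1}F$ are $1$--Lipschitz and $K$--equivariant, and take balls about $o$ onto balls. So the actions on $\lambda^{-1}F$ are equicontinuous, and converge as $\lambda\to\infty$ to a continuous action on the marked asymptotic cone $C$. The maps converge to an equivariant map $F\to C$. Let $M=M(C)$.

\step{The strained case.}
Suppose that $\En\ge2$ at all scales. Then all balls in $\R^k\times F$ and $\R^k\times C$ are $(k+1,2\delta_0/3)$--strained, by monotonicity from very large balls. By Lemma \ref{l:rigid}, the map $F\to C$ is a pointed $\epsilon$--approximation. So the relation between $M(F)$ and $X$ gives one between $M$ and $X$ whose error is at most a constant times $\epsilon$. Apply $S(m-1)$ with $s=a_0$ and $W=M[0,20]$ over $U(20)$, and straighten. This gives a cone chart with constant $2L_0$, and proves $C(2)$.

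\step{Locate the centres.}
For the second assertion, $C(\theta)$ allows the assumption that $\theta-\xi_0\le\En\le\theta+\xi_0$ at all scales at the base point. It is enough to construct a cone chart. Indeed, suppose that for each $q$ some such sequence has no $q$--transport. Taking a remote term from each gives a new sequence with the same properties, axial by Lemma \ref{l:axial}. A cone chart for it would give a transport with bounded constant, a contradiction.

Let $\lambda\to\infty$ so slowly that the approximations from $X$ to $\R^k\times F$ also show that $\lambda^{-1}X$ converges to $\R^k\times C$, compatibly with the bounded elements of $G$. Apply Lemma \ref{l:neck} at the scale $\lambda$. By Lemma \ref{l:flat}, $f-\pi$ is $o(1)$--Lipschitz on bounded sets. From now on a \emph{centre} is a pair $(c,\rho)$ with $c\in E$, with $d(p,c)$ and $\rho$ bounded, and with $\En(c,\rho)\le\theta+3\xi_0$. Centres have the following properties.
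\begin{itemize}
\item[(N1)] $(\pi-\pi(c),w_{c,\rho})$ is a pointed $2\epsilon$--approximation at scale $\rho$.
\item[(N2)] If $\rho'\le\rho$, then $d(c,c')\le3d(\pi c,\pi c')+\epsilon\rho$ and $d(w_{c,\rho},w_{c',\rho'})\le\epsilon\rho$.
\item[(N3)] If $g$ is bounded and its limit has component $\gamma\in K$, then $w_{gc,\rho}\circ g$ is within $o(\rho)$ of $\gamma\circ w_{c,\rho}$.
\end{itemize}
The last holds because $\Ex$ commutes with isometries.

On $U(100)$ define
\[ b(t)=\inf\bigl(\rho+d(t,\pi c)\bigr), \]
the infimum being over $c\in E$ within $10^3$ of $Gp$ and $0<\rho\le1$ with $\En(c,\rho)\le\theta+2\xi_0$. This function is invariant and $1$--Lipschitz. It is $o(1)$, since $\En\le\theta+\xi_0$ along the axis. By \eqref{e:monotone}, for $t\in B(\pi p,100)$ and bounded $\rho>b(t)$ there is a centre $(c,\rho)$ with $d(t,\pi c)\le\rho$.

\step{Construct the chart on the neck.}
Let $z=(t,w)\in M$, with $t\in B(\pi p,100)$ and $b(t)<|w|<100$. Relate $z$ to $x$ if, for some centre $(c,|w|)$ with $d(t,\pi c)\le|w|$, the point $(\pi x,w_{c,|w|}(x))$ is within $100\epsilon|w|$ of $z$. Saturate this relation under $G$. Let $\Omega_j$ be the set of $z\in E_M$ over $U(50-j)$ with $jb(\pi z)<|z|<50-j$.

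Take $z\in\Omega_4$, with a centre $(c,|z|)$ as above and $z\sim x$. Let $z'\sim x'$, where $z'$ is within $|z|/4$ of $z$, or $x'$ is within $|z|/4$ of $x$. By (N3) and Proposition \ref{p:smooth}(2), saturation alters the defining inequality for this pair only by $o(|z'|)$. By (N2), $|z'|$ is comparable to $|z|$, and $z'$ is within a constant times $\epsilon|z|$ of $(\pi x',w_{c,|z|}(x'))$. So by (N1) and (N2) the relation has error at most a constant times $\epsilon|z|$ on the radius $|z|/4$.

The radial direction gives one more strainer, and the coordinates of $\pi$ are flat on both spaces. Apply $S(m-1)$ with $W=\Omega_4$ and $s=\delta_0|z|/4$. The resulting $h$ has $\lip(\pi h-\pi)\le\sqrt k\,\eta_0$ and $d(\pi hz,\pi z)\le\eta_0|z|$. Straighten it, using a cutoff which is one on $\Omega_8$, is supported in $\Omega_5$, and has $\lip_z$ at most a constant times $1/|z|$. This is possible because $\eta_0$ is small.

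The result is a controlled fibred open embedding $\Phi\colon\Omega_{10}\to E_X$. For $z=(t,w)$ and any centre $(c,|w|)$ with $d(t,\pi c)\le|w|$,
\begin{equation}\label{e:radius}
\Bigl|d(\Phi z,c)-\sqrt{|w|^2+d(t,\pi c)^2}\Bigr|\le|w|/20.
\end{equation}
By Theorem \ref{t:local}(1), the image contains every $x\in E$ over $t\in B(\pi p,30)$ for which some centre $(c,\rho)$ satisfies
\begin{equation}\label{e:onto}
50\max\bigl(b(t),\rho+d(t,\pi c)\bigr)\le d(x,c)\le20.
\end{equation}

\step{Fill in below the neck.}
Let $t_0\in B(\pi p,20)$ with $b_0=b(t_0)>0$, and choose a centre $(c,2b_0)$ with $d(t_0,\pi c)\le2b_0$. The limit at $(c,b_0)$ is $\R^k\times F'$, and $\pi$ converges to its projection. Since the energy of a centre is less than $3$, $F'$ has no line. The images of $\lim c$ under the marked isometry group $K'$ of $F'$ lift to centres, so by (N2) they form a bounded set. Hence $K'$ is compact.

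Let $o'$ be the point of $F'$ given by Lemma \ref{l:core}, and let $c'\in E$ converge to $(0,o')$. Then $(c',b_0)$ is axial. By (N2), applied to $c$ and $gc$, the map $\pi$ is an axis projection there.

By the definition of $b$, nearby points $x\in E$ over $B(t_0,b_0/2)$ have $\En(x,b_0/4)>\theta$. By translation, $\En(\cdot,1/4)\ge\theta$ on all of $\R^k\times E_{F'}$. So $T(\theta)$ applies, with $s=b_0/4$, to $X$ and the model $M(F')$ at $(c',b_0)$. After straightening, it gives a controlled fibred open embedding into $E_X$ of any fixed bounded part of $E_{M(F')}$ over $U_0=G\cdot B(t_0,b_0/2)$. This embedding is within $o(b_0)$ of the relation.

The map of Lemma \ref{l:core} is $K'$--equivariant, so it induces a map from part of $M'=M(T_{o'}F')$ to $M(F')$. Composing gives a controlled fibred open embedding $e\colon M'[0,2b_0)\to E_X$ over $U_0$. It takes the zero section to within $b_0$ of $Gc'$, and its image is within $O(b_0)$ of $Gc'$. For any prescribed fixed $R_1$, the image of $M'[0,b_0/2]$ can be made to contain all points of $E_X$ over $U_0$ within $4R_1b_0$ of $Gc'$.

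Now apply Lemma \ref{l:fill} to $\Phi$ and $e$, in the unit $R_1b_0$, with $d(\cdot,Gc')$ as the function $\rad$ and the domain of $e$ dilated accordingly. First take $R_1$ large, and then take $R$ large and $\mu$ small. Hypothesis (1) of the lemma follows from \eqref{e:radius} and \eqref{e:onto}. By (N1), the same sets $E^j$ are empty in $C$ and in $F'$. The result is an open embedding of $M[0,15)$ over $U_0$ which agrees with $\Phi$ outside a radius $O(b_0)$. Its image in each fibre is the union of $\Phi(M(1,15))$ and $\{\rad\le8\}$, independently of $t_0$.

The constants are uniform in $t_0$, since $t_0$ was an arbitrary sequence. By Lemma \ref{l:patch}, with $s=b/2$, these embeddings combine over $\{b>0\}$. So $\Phi$ now extends over the whole fibres there, having been changed only where $|z|\le R_2b(\pi z)$, for some fixed $R_2\ge10$.

\step{Close up along the axis.}
Let $b(t)=0$. For each index, a minimizing sequence in the definition of $b(t)$ is Cauchy by (N2). Its limit $c(t)\in E$ is independent of choices, and $(c(t),\rho)$ is a centre for every bounded $\rho>0$. Put $\Phi(t,0)=c(t)$. By (N1) this respects the marking. By \eqref{e:radius} and \eqref{e:onto}, $\Phi$ is injective on the fibre over $t$ and its image contains $\{\rad\le8\}$ there. So the image of $\Phi$ is a neighbourhood of $c(t)$.

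It remains to compare $d(\Phi z,c(t))$ with $d(t,t')+|w|$, for $z=(t',w)$. The point $\Phi z$ is within $O(|w|+b(t'))$ of a centre of radius $O(|w|+b(t'))$, or equals $c(t')$. Since $b(t')\le d(t,t')$, (N2) gives the upper bound. For the lower bound, use that $\pi$ is $2$--Lipschitz when $|w|\le R_2d(t,t')$, and \eqref{e:radius} with $c=c(t)$ otherwise. So $\Phi$ is controlled at every point, and by \eqref{e:radius} it restricts to a cone chart.
\end{proof}

\begin{proposition}\label{p:extend}
$C(\theta)$ implies $T(\theta)$.
\end{proposition}

\begin{proof}
Let $L$ be the constant in $C(\theta)$. It does not depend on $\eta$, so it may be assumed that $\sqrt k\,\eta<1/2L$. Let $\tau$ be the value of $\delta$ given by $S(m-1)$ for $n,k+1,l,v,\eta$. Fix $\xi>0$ small enough for Lemma \ref{l:axial} with this $\tau$. By Lemma \ref{l:rigid} it can also be arranged that, in a nonnegatively curved space, if $\En_\tau$ varies by at most $\xi$ over all scales at a point, then $\En$ varies by at most $\xi_0$.

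The conclusion of $T(\theta)$ will be proved for this $\eta$ under the additional hypothesis $\En_\tau(x,s(x))\ge\theta'-o(1)$ on $W$, for $\theta'=2,2-\xi,2-2\xi,\dots$. Once $\theta'\le0$ this hypothesis is empty. For $\theta'=2$, all balls of radius at most $s$ about points of $W$ are $(k+1,2\tau/3+o(1))$--strained. It is then enough to apply $S(m-1)$ at the scale $\varepsilon s$, with $\varepsilon\to0$ slowly. So assume the conclusion for $\theta'\le2$, and take a limit datum satisfying the hypothesis for $\theta'-\xi$.

\step{Isolate the bad set.}
Let $\varepsilon\to0$ slowly, and put $r=\varepsilon^2s$ and $r'=\varepsilon^3s$. Let
\[ W_1=E_X\cap\bigcup_{x\in W}B(x,\varepsilon s(x)),\qquad Z=\{x\in W_1:\En_\tau(x,r'(x))<\theta'\}. \]
By \eqref{e:monotone}, the inductive hypothesis applies to $W_1\setminus Z$ at the scale $r'$. Let $h$ be the resulting embedding.

For $p\in Z$, the limit at $(p,r)$ has $\theta'-\xi\le\En_\tau\le\theta'$ and $\En\ge\theta$ at all scales at the base point. By Lemma \ref{l:axial}, $(p,r)$ is pinched, and the points of $Z$ within $O(r)$ of $p$ converge to the axis. Points of $E_Y$ related to $p$ have the same limit and are also pinched.

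Choose a maximal $r$--separated family of orbits $Gp_\alpha$ among the points of $Z$ within $10^3r$ of $W$. Proposition \ref{p:smooth} gives axis projections $\pi$ on $X$ and $\pi'$ on $Y$ to one manifold $N$. Define $\rad$ using the union of these orbits. Call $\alpha$ \emph{active} if $p_\alpha$ is within $100r$ of $W$. Put $U_\alpha(c)=G\cdot B(\pi p_\alpha,cr)$, and let $U(c)$ be the union of these sets over the active $\alpha$.

For each unit linear form $\ell$ on $\R^k$, the functions $\ell\pi$ and $\ell\pi'$ are a flat pair at the scale $r'$. So, within $O(r)$ of an active orbit and outside $Z$,
\begin{equation}\label{e:tame}
d(\pi'h,\pi)=o(r),\qquad\lip\bigl(\ell\circ(\pi'h-\pi)\bigr)\le\eta+o(1).
\end{equation}

\step{Make the map fibred.}
For an active $\alpha$, choose invariant cutoffs $\chi\le\chi'$ with $\lip=O(1/r)$ as follows. The function $\chi$ is one at the points over $U_\alpha(8)$ with $\rad\le3r$ and $d(\cdot,Z)\ge a_0r$. The function $\chi'$ is one on the $a_0r/10$--neighbourhood of the support of $\chi$. It is supported over $U_\alpha(9)$, where $\rad\le5r$ and $d(\cdot,Z)\ge a_0r/10$. Put
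\[ \sigma_1=\pi+\chi'(\pi'h-\pi),\qquad\sigma_2=\pi+(\chi'-\chi)(\pi'h-\pi). \]
By \eqref{e:tame} and the choice of $\eta$, the $L$--transport applies to both maps. The controlled homeomorphism $\Theta=\Psi_{\sigma_1}^{-1}\Psi_{\sigma_2}$ moves points by $o(r)$, is the identity where $\chi=0$, and satisfies $\sigma_1\Theta=\sigma_2$. Therefore
\[ \pi'h\Theta=\pi+(1-\chi)(\pi'h-\pi). \]
Replace $h$ by $h\Theta$. This preserves its domain and image, the estimates \eqref{e:tame}, and the equation $\pi'h=\pi$ wherever it held.

Colour the active indices with boundedly many colours so that the sets $U_\alpha(10)$ of one colour are disjoint, and treat the colours in turn. Afterwards $h$ is fibred at all points over $U(8)$ with $\rad\le3r$ and $d(\cdot,Z)\ge a_0r$.

\step{Extend over the bad set.}
Let $X_0$ be the tube $\{\rad<2r\}$ in $E_X$. For $t\in U(6)$, define an embedding $H_t$ of $X_0$ over $G\cdot B(t,r)$ as follows. If $t$ is at least $3r$ from every $\pi(Gp_\beta)$, take $H_t=h$. Otherwise let $t\in U_\alpha(6)$, and let $\Phi$ and $\Phi'$ be cone charts of $X$ and $Y$ at $\alpha$. Apply Lemma \ref{l:fill} to $h\Phi$ and $e=\Phi'D_{20}$, in the unit $100a_0r$, with $R=100$ and $\mu=1/100$. This gives an $H_t$ which equals $h$ where $\rad\ge10^5a_0r$.

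In both cases the image in a fibre is the union of $h\{r/2\le\rad<2r\}$ and $\{\rad\le r\}$. Lemma \ref{l:patch} gives a controlled fibred open embedding $H$ of $X_0$ over $U(6)$. It equals $h$ where $\rad\ge r/100$, and over points more than $9r/2$ from every $\pi(Gp_\beta)$. In particular $H(x)$ is within $r/10$ of the points related to $x$.

On the $r$--neighbourhood of $W$ in $E_X$, use $H$ where it is defined and $h$ elsewhere. The domain of $H$ contains all points of $Z$ in this neighbourhood. All nearby indices are active, so the two maps agree within $r/2$ of the frontier of that domain. Two points with the same image are within $r/2$ of each other, and so the new map is an open embedding. It is controlled and is within $r/10=o(s)$ of the relation. A point of $E_Y$ related to $x\in W$ lies in the image of $H$ if $x$ lies over $U(5)$ and $\rad(x)<r/2$. Otherwise it is the image under $h$ of a point near $x$ at which nothing has changed.

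Finally, let $(f,f')$ be a flat pair at $x\in W$. If $x$ is not within $O(r)$ of an active orbit, the estimate for $\lip_x(f'h-f)$ is inherited from the scale $r'$. Otherwise the limit at $(x,r)$ splits off no more than $\R^k$. By Lemma \ref{l:flat}, the pair then differs from some $(\ell\pi,\ell\pi')$ by $o(1)$--Lipschitz functions. The estimate follows from \eqref{e:tame}, or from the fact that $H$ is fibred.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Propositions \ref{p:cone} and \ref{p:extend} give $T(0)$ after finitely many steps. Suppose that $S(m)$ fails for some $n,k,l,v,\eta$, and take counterexamples with $\delta=1/i$ and $L=i$. They form a limit datum. Apply $T(0)$ with $\eta/2$. The resulting maps have bounded constants and satisfy (1) and (2). A sequence of functions violating (3) would differ from a flat pair by functions which are $o(1)$--Lipschitz on the balls of radius $2s$. So (3) holds too, a contradiction.
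\end{proof}

\subsection{Global results}

\begin{proof}[Proof of Theorem B]
Replace $G$ by the closure of its image in $\Isom(X)\times\Isom(Y)$. Then $\psi$ is equivariant to within $2\delta$. An element which moves a point of one space a bounded distance does the same in the other, so both actions are proper. Put $x\sim y$ if $d(\psi(gx),gy)\le10\delta$ for some $g$. This relation is invariant and has error at most $25\delta$ on every radius.

By volume comparison, balls of radius $R\le1$ have volume at least $v'R^n$, where $v'=v'(n,v)>0$. Let $\delta_1$ and $L$ be given by Theorem \ref{t:local} for $m=n$, $k=0$, $v'$ and $\eta=1$. If $\delta_*$ is small, that theorem applies with $W=E_X=X$, $E_Y=Y$ and $s=25\delta/\delta_1$. It gives an equivariant homeomorphism of $X$ onto $Y$ within $s$ of $\psi$. This map respects the $E^j$ and changes lengths by a factor of at most $L$.
\end{proof}

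\begin{proof}[Proof of Theorem A]
Rescale so that the curvature is at least $-1$. By Theorem \ref{t:hom}, $G_i$ acts on $X$ through a homomorphism $\phi_i$, and the approximations are equivariant to within $o(1)$. Volumes of unit balls converge, so Theorem B applies for large $i$. Since $h_i$ is a conjugacy and $G_i$ acts effectively on $X_i$, the map $\phi_i$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary C]
The class is compact, and the volumes of its unit balls have a positive lower bound. Each member $X$ has a Gromov--Hausdorff neighbourhood in which every $Y$ has an $L$--bi-Lipschitz homeomorphism to $X$ conjugating $\Isom(Y)$ into $\Isom(X)$. Otherwise a sequence of exceptions would subconverge equivariantly, contradicting Theorem A. Take a finite subcover.
\end{proof}

\section{Orbifolds}

A Riemannian orbifold with sectional curvature at least $\kappa$ is an Alexandrov space with the same bound. As in \cite{har}, an \emph{orbifold homeomorphism} is a homeomorphism which lifts locally to equivariant homeomorphisms of charts. The local group $\Gamma_x$ is a finite subgroup of $\mathrm O(n)$, defined up to conjugacy.

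\begin{proof}[Proof of Theorem D]
The orders of the local groups are uniformly bounded \cite{sta}, so they lie in finitely many conjugacy classes $\Gamma^1,\dots,\Gamma^l$. The closure $E^j$ of the set of points with local group $\Gamma^j$ is extremal \cite[\S4]{har}. The orbifolds marked in this way form a precompact family. They can therefore be divided into finitely many classes such that Theorem B, with the trivial group, applies to any two members of a class. Let $h$ be the resulting homeomorphism. Since $\Gamma_x$ is the largest $\Gamma^j$ with $x\in E^j$, the map $h$ preserves local groups.

It remains to lift $h$. Consider first the strata of codimension at most two. If the local group is generated by reflections, the chart is assembled from copies of a chamber, and $h$ lifts because it takes walls to walls. If the local group consists of rotations, the chart is a cyclic branched cover. The complement of the stratum has local fundamental group $\mathbb Z$, and $h$ and $h^{-1}$ lift because the two covers have the same degree.

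Now take a small ball in any chart. The complement of the fixed subspaces of codimension at least three is simply connected. Any two lifts to local homeomorphisms on a connected open set differ by an element of the local group of the target. So the local lifts continue to one lift on this complement.

A chart preserves the distance from a given point to all sufficiently near points. Hence the lift has $\lip\le L$, and extends to an $L$--Lipschitz map of the ball. The same holds for $h^{-1}$. The composite of the two lifts covers the identity, so it is an element of the local group. Thus the lift is $L$--bi-Lipschitz near the centre, and by the uniqueness just noted it is equivariant.
\end{proof}

\section{Smoothing the orbits}\label{s:smoothing}

It remains to prove Proposition \ref{p:smooth}. Embeddings in function spaces are a standard way to construct equivariant fibrations \cite{cfg}. The equation which defines $P$ below is of the kind used by Fefferman, Mitter and Narayanan to fit manifolds to data \cite{fmn}.

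\begin{proof}[Proof of Proposition \ref{p:smooth}]
The two parts are treated together. In (1) replace $K$ by the trivial group, and in (2) let there be a single index $\alpha$. Put $Q=\R^k\times K$ and $Q_R=B_R\times K$. The group $\mathcal L=\Isom(\R^k)\times K$ acts on $Q$ on the left, and $K$ acts on the right.

Write $r_\alpha=r(p_\alpha)$. Let $r_\alpha f_\alpha$ be a strainer map vanishing at $p_\alpha$ in (1), and the coordinates of $\pi$ in (2). Call $(\alpha,g,\beta)$ \emph{near} if $d(p_\alpha,gp_\beta)=O(r_\alpha)$. In that case $g$ converges to an isometry between the limits at $p_\beta$ and $p_\alpha$, which preserves the Euclidean factors and the axes.

Choose Borel maps $\phi_{\alpha\beta}\colon G\to\mathcal L$ which converge, on near triples, to the Euclidean part of this isometry in (1) and to the whole isometry in (2). For example, take the best fit from a finite subset of $\mathcal L$, tested on a finite set of points, and let both sets grow slowly. On near triples,
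\begin{equation}\label{e:cocycle}
\begin{aligned}
\phi_{\alpha\beta}(g)\phi_{\beta\gamma}(g')&=\phi_{\alpha\gamma}(gg')+o(1),\\
|\phi_{\alpha\beta}(g)(0)|&=d(p_\alpha,gp_\beta)/r_\alpha+o(1).
\end{aligned}
\end{equation}

\step{Embed the charts.}
Let $I$ be the disjoint union of one copy of $G$ for each $\beta$. Give it the left-invariant measure $\nu$ for which $\{(g,\beta):d(p_\beta,gp_\beta)\le r_\beta\}$ has measure one for each $\beta$. By packing, the set of all $(g,\beta)$ with $d(p_\alpha,gp_\beta)\le Rr_\alpha$ has bounded measure for each fixed $R$.

Fix $R\ge10$, and regard $K$ as a group of orthogonal matrices. Put $b(t,\gamma)=\chi(t)(1,t,\gamma)$, where $\chi$ is smooth, equals one on $B_{10R}$ and is supported in $B_{20R}$. This is a $K$--equivariant map from $Q$ to a Euclidean space $V$. The group $G\times K$ acts orthogonally on $\mathcal H=L^2(I,\nu;V)$. Define $J_\alpha\colon Q_{50R}\to\mathcal H$ by
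\[ J_\alpha(q)(g,\beta)=b\bigl(\phi_{\beta\alpha}(g^{-1})q\bigr) \]
if $d(p_\alpha,gp_\beta)\le100Rr_\alpha$, and by zero otherwise.

All derivatives of $J_\alpha$ are bounded. The terms with $\beta=\alpha$ and $d(p_\alpha,gp_\alpha)\le r_\alpha$ show that $|J_\alpha(q)-J_\alpha(q')|\ge c\,d(q,q')$ for $q\in Q_{8R}$, with $c>0$ fixed, and that $|J_\alpha(q)|\ge1$ there. By \eqref{e:cocycle}, $gJ_\beta-J_\alpha\circ\phi_{\alpha\beta}(g)$ tends smoothly to zero, where defined, for near triples. For other triples the values of $gJ_\beta$ and $J_\alpha$ have disjoint supports.

\step{Average the projections.}
The nearest point projection $\Pi_\alpha$ to the image of $J_\alpha$ is defined, with bounded derivatives, on a tube of fixed width about $J_\alpha(Q_{4R})$. Choose $K$--invariant smooth cutoffs $\chi_\alpha$ with bounded derivatives, supported in a thin tube about $J_\alpha(Q_{3R})$ and equal to one on a thinner one about $J_\alpha(Q_{2R})$. Put
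\[ \Pi(z)=\frac{\int\chi_\beta(g^{-1}z)\,g\Pi_\beta(g^{-1}z)\,d\nu(g,\beta)}{\int\chi_\beta(g^{-1}z)\,d\nu(g,\beta)}. \]
This map is $G\times K$--equivariant. Near $J_\alpha(Q_R)$ the denominator is at least one, and every term which occurs is smoothly $o(1)$--close to $\Pi_\alpha$. Hence so is $\Pi$.

The spectrum of $D\Pi(z)$ lies near $\{0,1\}$. Let $S(z)$ be the spectral projection for the part near $0$. It is smoothly $o(1)$--close to the orthogonal projection onto the normal space at $\Pi_\alpha(z)$. Consider the invariant equation
\[ S(z)\bigl(z-\Pi(z)\bigr)=0. \]
Write $z=J_\alpha(q)+y$, with $y$ normal at $J_\alpha(q)$. Projection onto that normal space is injective on the image of $S(z)$, and turns the equation into $y+o(1)=0$, with a smoothly small error. So it has a unique small solution $y(q)$, which tends smoothly to zero.

Put $\iota_\alpha(q)=J_\alpha(q)+y(q)$, and let $P$ be the union of the $G$--translates of the sets $\iota_\alpha(Q_R)$. This is a manifold on which $K$ acts freely. The maps $\iota_\alpha^{-1}g\iota_\beta$ are smoothly $o(1)$--close to $\phi_{\alpha\beta}(g)$ for near triples, and the charts are disjoint for other triples. Average the metrics $r_\beta^2|dt|^2$ and the trivial connections of the charts with the weights above. This gives an invariant metric on $N=P/K$ and an invariant connection on $P$, with the required limits. Now let $R\to\infty$ slowly.

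\step{Project the space.}
Write $\iota_\beta$ also for the induced chart of $N$. In (1), fix $R'$. For $x$ within $R'r$ of the orbits, let $\pi(x)$ be the Riemannian centre of mass \cite{gk} of the points $g\iota_\beta f_\beta(g^{-1}x)$ with respect to the measure
\[ \bigl(2R'-d(x,gp_\beta)/r_\beta\bigr)_+\,d\nu(g,\beta). \]
The map $\pi$ is equivariant. Work in the chart $\iota_\alpha$, at the scale $r_\alpha$. Each map being averaged has the same limit as $f_\alpha$, so by Lemma \ref{l:flat} their difference is $o(1)$ in Lipschitz norm. The normalized weights are boundedly Lipschitz in $x$, and the metric converges smoothly to the Euclidean one. So $\pi-f_\alpha$ is also $o(1)$ in Lipschitz norm. Letting $R'\to\infty$ slowly gives an axis projection at every $p_\alpha$. The same formula, with the points $p'_\beta$ and with strainers related to those in $X$, gives $\pi'$.

In (2), apply the same averaging to the given manifold and its chart, using smooth weights. This gives an equivariant smooth map from the given manifold to $P/K$, which converges smoothly to the identity in the charts. Pull back $P$ and its connection along this map.
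\end{proof}

\end{document}
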